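# (φ,Γ)-modules and the primitive comparison theorem without properness

Claude

*Autonomous unpublished manuscript*

**Abstract.** Given an arbitrary rigid space $X$ over a $p$-adic field and a local system $L$ on it, we construct a period sheaf whose cohomology is Fontaine's $(\varphi,\Gamma)$-module of the geometric étale cohomology of $L$, whenever the latter is finitely generated. No properness, smoothness or integral model is needed. The proof rests on a dichotomy for mod $p$ coefficients: either the primitive comparison theorem holds, or wild inertia acts faithfully on the cohomology.

## 1. Introduction

Fix a prime $p$ and a complete discretely valued field $K$ of characteristic $0$, with perfect residue field $k$ of characteristic $p$. Let $C$ and $K_\infty$ be the completions of $\overline K$ and $K(\mu_{p^\infty})$. Write $H_K\subset G_K$ for the subgroup fixing $K_\infty$, $P_K$ for the wild inertia subgroup of $H_K$, and $\Gamma_K=G_K/H_K$. To a finitely generated $\mathbf Z_p$-representation $V$ of $G_K$, Fontaine [Fo2] attaches an étale $(\varphi,\Gamma)$-module $D(V)$ over a Cohen ring $\mathbf A_K$ of the field of norms. Its perfect version is $\widetilde D(V)=(V\otimes W(C^\flat))^{H_K}$.

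Andreatta and Iovita [AI, Thm. 5.1] described $\widetilde D$ geometrically. If $X$ is the generic fibre of a smooth proper $\mathcal O_K$-scheme and $L$ is a local system of $\mathbf Z/p^s$-modules on $X$, then

$$(*)\qquad H^i\big(X_{K_\infty},L\otimes W(\mathcal O^\flat)\big)\cong \widetilde D\big(H^i(X_C,L)\big).$$

They work on Faltings' site of the model, with the sheaf $A_{\rm inf}$, and invert $[\varepsilon]-1$. We use the v-site instead. Their main input is the *primitive comparison theorem*, which says for $pL=0$ that

$$(**)\qquad H^i(X_C,L)\otimes\mathcal O_C/p\longrightarrow H^i(X_C,L\otimes\mathcal O^+/p)$$

is an almost isomorphism. It is due to Faltings [Fa]. Scholze extended it to all proper rigid spaces ([Sc2, Thm. 5.1], [Sc3, Thm. 3.17]), so that $(*)$ is known for these. Pignon-Ywanne [PY] proved a version of $(**)$ with compact support for Zariski open subsets of smooth proper spaces and for period domains. These proofs all rely on properness, of the space or of the strata of a compactification. Some hypothesis is needed, since $(**)$ fails for a disc.

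We determine exactly when $(*)$ and $(**)$ hold, and we replace $\widetilde D$ by $D$. Rigid spaces are assumed quasi-separated, with a countable affinoid covering. We write $X=\bigcup X_n$ as an increasing union of quasi-compact opens. We say that $(X,L)$ *satisfies primitive comparison* if, for every $i$, the maps $(**)$ for the $X_n$ form an isomorphism of pro-systems of almost modules. For quasi-compact $X$ this is the usual statement.

I) *Local results.* In §3 we define a period sheaf $\mathbb A$ without using coordinates or models. On a toric chart, its cohomology modulo $p$ is that of the imperfect relative $(\varphi,\Gamma)$-module of [An] under the geometric group $\mathbf Z_p^d$ (Theorem 3.5). So these complexes glue on the generic fibre, whereas [AI, Thm. 4.1] glues the cohomology groups of the associated Herr complexes on a smooth model.

II) *Global results.* The main theorem says that $(*)$ holds as soon as either side is finitely generated in all degrees.

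**Theorem A.** *Let $X$ be any rigid space over $K$, and $L$ a local system of finite free modules over $\mathbf Z_p$ or $\mathbf Z/p^s$. The groups $H^i(X_C,L)$ are all finitely generated over $\mathbf Z_p$ if and only if the left-hand sides of $(*)$ are all finitely generated over $W(K_\infty^\flat)$. In that case $(*)$ holds for all $i$, and moreover*
$$H^i(X,L\otimes\mathbb A)\cong D\big(H^i(X_C,L)\big).$$

Theorem 6.1 also allows non-free coefficients and profinite cohomology. Usually finiteness is deduced together with $(**)$ from properness. Here we deduce $(**)$ from finiteness, and in fact from much less.

**Theorem B.** *Let $X$ be any rigid space over $K$ and $L$ an $\mathbf F_p$-local system. Either $(X,L)$ satisfies primitive comparison, or $P_K$ acts faithfully on some $H^i(X_C,L)$.*

*If $X$ is quasi-compact, the two cases exclude each other. The first then holds if and only if every $H^i(X_C,L)$ has bounded ramification, and if and only if these groups are unchanged by all complete algebraically closed extensions of $C$.*

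Theorem 5.1 gives the corresponding equivalences for every $X$. In particular, if the groups $H^i(X_C,L)$ are all finite, they do not change when $C$ is enlarged. Theorem B also applies to Drinfeld's symmetric spaces, whose cohomology is infinite but carries an action of $G_K$ through characters [CDN, Thm. 1.1].

The imperfect ring is essential even for Theorem B. The failure of $(**)$ is measured by a Frobenius module $Q$, and if $P_K$ does not act faithfully then $\varphi-1$ is bijective on $Q$. Over a perfect field this does not force $Q=0$: consider $C'^\flat/C^\flat$ for an algebraically closed $C'\supsetneq C$. But $\mathbb A$ descends $Q$, up to isogeny, to $k[[\pi]]$. There, Artin–Schreier equations with a pole of order prime to $p$ have no solutions.

The definition of $\mathbb A$ is modelled on Colmez's ring $\mathbf B_{\rm Sen}$ [Co] and on the analytic vectors of Berger–Rozensztajn [BR] and Porat [Po]. For a point, our decompletion is a variant of theirs. The estimates follow the Tate–Sen method as in [AI, §7] and [KL]. Other coordinate-free approaches are the Laurent $F$-crystals of [BS] and [MW], which use a formal model, and the analytic prismatization of [ALRS], which has rational coefficients. Our arguments use that $X$ is defined over a discretely valued field, and we make no claim otherwise.

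**Contents.** 1. Introduction. 2. Preliminaries. 3. An imperfect period sheaf. 4. The cohomology of the imperfect period sheaf. 5. Wild inertia and primitive comparison. 6. The $(\varphi,\Gamma)$-modules of a rigid space. 7. Appendix I: Tate–Sen estimates. 8. Appendix II: Frobenius modules.

# I. Local Theory

## 2. Preliminaries

**2.1. The rings.** Put $K_0=W(k)[1/p]$, $\varepsilon=(1,\zeta_p,\dots)\in C^\flat$ and $\pi=\varepsilon-1$. Let $E=k((\pi))$ be the field of norms of $K_0$ and $\widetilde E$ its completed perfection, with valuation rings $E^+$ and $\widetilde E^+$. The $\varepsilon^a$ with $a\in\mathcal I:=\mathbf Z[1/p]\cap[0,1)$ form an orthonormal basis of $\widetilde E$ over $E$. Let $\mathfrak m\subset\mathcal O_C^\flat$ be the maximal ideal and $J=C^\flat/\mathfrak m$.

The group $H_K$ is the absolute Galois group of the field of norms $E_K$. So $P_K$ is torsion free, and the upper ramification groups $H_K^u\subset P_K$, $u>0$, are all nontrivial. A module has *bounded ramification* if some $H_K^u$ acts trivially. We extend $D$ and $\widetilde D$ to discrete torsion modules by direct limits, and to profinite modules by inverse limits.

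**2.2. Modules.** A map of $E^+$-modules is an *isogeny* if a power of $\pi$ kills its kernel and cokernel. An $\widetilde E^+$-module $M$ is *firm* if $(\pi^{1/p^\infty})\otimes M\to M$ is bijective. Firmness is preserved by kernels, cokernels, and linear functors commuting with filtered colimits. An almost isomorphism of firm modules is an isomorphism.

A tower $(M_n)$ is *pro-zero* if for each $n$ some map $M_m\to M_n$ vanishes. A *pro-isomorphism* is a map of towers with pro-zero kernel and cokernel.

**2.3. Sheaves.** Cohomology is taken on the v-site [Sc4]. It agrees with étale cohomology for torsion local systems, and it commutes with filtered colimits on quasi-compact spaces. Countable products of sheaves are exact. Cohomology with $p$-adic coefficients means the derived limit of the cohomology modulo $p^s$.

Let $\mathcal O^{\flat\circ\circ}\subset\mathcal O^\flat$ be the sheaf of topologically nilpotent elements, and put $\mathcal T=\mathcal O^\flat/\mathcal O^{\flat\circ\circ}$. Since $\varphi-1$ is bijective on $\mathcal O^{\flat\circ\circ}$, we have an exact sequence
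$$0\to\mathbf F_p\to\mathcal T\xrightarrow{\varphi-1}\mathcal T\to0.\tag{2.3.1}$$

**2.4. Lemma.**

1. *The sheaves $\mathcal O^\flat$, $\mathcal O^{\flat\circ\circ}$ and $\mathcal T$ are acyclic on affinoid perfectoid spaces.*
2. *Let $U$ be a quasi-compact rigid space, $pL=0$, and $K_\infty\subset F\subset F'$ perfectoid fields. Then $H^i(U_F,L\otimes\mathcal T)$ is a firm torsion module with bijective $\varphi$. Its base change to $\mathcal O_{F'}^\flat$ is $H^i(U_{F'},L\otimes\mathcal T)$.*
3. *A firm $\mathcal O_C^\flat$-module with discrete semilinear $H_K$-action is acyclic for all closed subgroups of $H_K$. If $M$ is a firm torsion $\mathcal O_{K_\infty}^\flat$-module, then $(M\otimes\mathcal O_C^\flat)^{H_K}=M$.*

*Proof.* By firmness it suffices to know the almost versions. Part (1) is then [Sc4, Prop. 8.8]. For (2), compute with a hypercover by affinoid perfectoids trivializing $L$, and use [Sc1, Prop. 6.18] and flatness. Part (3) is almost Galois descent for perfectoid fields. ∎

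## 3. An imperfect period sheaf

Except in 3.3, we take $K=K_0$ in this section, so $\Gamma=\Gamma_K=\mathbf Z_p^\times$. Put
$$\gamma=1+p^2\in\Gamma,\qquad \Delta=\gamma-1\in\mathbf Z[\Gamma],\qquad c=p+1.$$
What matters about $c$ is that $p<c\le p^2-1$.

**3.1. Definition.** Let $\rho:\operatorname{Spd}K_\infty\to\operatorname{Spd}K$ be the natural $\Gamma$-torsor, and $\widetilde{\mathbb A}_s=\rho_*W_s(\mathcal O^\flat)$. Define $\mathbb A_s\subset\widetilde{\mathbb A}_s$ as the union over $r\ge0$ of the subsheaves
$$\{f:\ \Delta^nf\in[\pi]^{cn-r}\rho_*W_s(\mathcal O^{\flat\circ\circ})\text{ for all }n\ge0\}.$$
Put $\mathbb A=\varprojlim\mathbb A_s$, $\mathbb E=\mathbb A_1$, $\widetilde{\mathbb E}=\widetilde{\mathbb A}_1$ and $\widetilde{\mathbb E}^{\circ\circ}=\rho_*\mathcal O^{\flat\circ\circ}$. Let $\mathbb E^{\circ\circ}\subset\mathbb E$ be the subsheaf given by $r=0$.

By 2.4(1), $R\Gamma(X,L\otimes\widetilde{\mathbb A}_s)=R\Gamma(X_{K_\infty},L\otimes W_s(\mathcal O^\flat))$.

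Let $Y$ be affinoid perfectoid over $K_\infty$ and $R=\mathcal O^\flat(Y)$. Then $\widetilde{\mathbb A}_s(Y)$ consists of the continuous functions $\Gamma\to W_s(R)$, with $\Gamma$ acting by translation. On each coset of $\gamma^{\mathbf Z_p}$ such a function has a Mahler expansion $f(g\gamma^z)=\sum a_n\binom zn$. The condition in 3.1 says that $a_n\in[\pi]^{cn-r}W_s(R^{\circ\circ})$ for all $n$.

**3.2. Lemma.**

1. *$\mathbb A_s$ is a sheaf of $\mathbf A_K$-algebras, stable under $\varphi$ and $\Gamma$. It is flat over $\mathbf Z/p^s$, and $\mathbb A_{s+1}/p^s=\mathbb A_s$. The subsheaf $\mathbb E^{\circ\circ}$ is a $\varphi$-stable $E^+$-module, and $\mathbb E=\mathbb E^{\circ\circ}[1/\pi]$.*
2. *The sequence $0\to\rho_*\mathbf Z/p^s\to\mathbb A_s\xrightarrow{\varphi-1}\mathbb A_s\to0$ is exact.*

*Proof.* (1) The product $\binom zm\binom zn$ is an integral combination of the $\binom zj$ with $j\le m+n$, so $\mathbb A_s$ is a ring. Stability is clear. The rescaled coefficients $[\pi]^{-cn}a_n$ identify the group $\mathbb A_s(Y)$ with a finite power of $W_s(R')$, where $R'$ is the perfect ring of bounded sequences in $R$. This gives flatness and compatibility in $s$.

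Write $\mathbf A_K/p^s=W_s(k)((\mu))$ with $\mu=[\varepsilon]-1$, and consider the bounded subring $\Lambda=W_s(k)[[\mu]][p/\mu^c]$. We have $\gamma(\mu)/\mu\in1+\mu^c\Lambda$, and hence $\Delta(\mu^j\Lambda)\subset\mu^{j+c}\Lambda$ for $j\in\mathbf Z$. As $\mu^{p^{s-1}}=[\pi]^{p^{s-1}}$, it follows that $\mathbf A_K/p^s\subset\mathbb A_s$. For $s=1$ we get
$$|\Delta^na|\le|\pi|^{cn}|a|\qquad(a\in E),\tag{3.2.1}$$
which gives the assertions about $\mathbb E^{\circ\circ}$.

(2) We may take $s=1$. Frobenius acts by $a_n\mapsto a_n^p$. Almost all $a_n$ lie in $R^{\circ\circ}$, where $\varphi-1$ is a bijective isometry. The remaining equations are solved on a finite étale cover. The kernel consists of the finite Mahler sums with coefficients in $\mathbf F_p(Y)$, which are the sections of $\rho_*\mathbf F_p$. ∎

**3.3. General $K$.** The pullback of $\rho$ to $\operatorname{Spd}K$ is a finite union of copies of $\operatorname{Spd}K_\infty$. The idempotent of the distinguished copy is, locally, a locally constant function on $\Gamma$ with values in $\{0,1\}$. It therefore lies in $\mathbb A_s$. The factors it cuts out are by definition the sheaves $\mathbb A_s$ and $\widetilde{\mathbb A}_s$ for $K$.

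Regarding a rigid space over $K$ as one over $K_0$ replaces its geometric cohomology by the induced $G_{K_0}$-module. It replaces $D$, $\widetilde D$ and the cohomology of our sheaves by their inductions from $\Gamma_K$ to $\Gamma$. We use this repeatedly to reduce to $K=K_0$.

**3.4. Small affinoids.** An affinoid $U$ is *small* if it is given a map to $\operatorname{Spa}K\langle t_1^{\pm1},\dots,t_d^{\pm1}\rangle$ that is a composite of rational localizations and finite étale maps. Smooth spaces are locally small [Sc2, Lemma 5.2].

Adjoining $\mu_{p^\infty}$ and the $t_j^{1/p^\infty}$ gives an affinoid perfectoid torsor $\widetilde U\to U$ under $\mathcal G=\mathbf Z_p^d\rtimes\Gamma$. Put $\widetilde S=\mathcal O^\flat(\widetilde U)$, $x_0=\varepsilon$ and $x_j=t_j^\flat$. Tilting and completed perfection preserve rational subsets, finite étale covers and étale sites. Hence $\widetilde S$ is the completed perfection of a $\mathcal G$-stable affinoid algebra $S$, étale over $E\langle x_1^{\pm1},\dots,x_d^{\pm1}\rangle$.

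Let $L$ be an $\mathbf F_p$-local system on $U$, trivialized by a finite Galois cover $U_1$ with group $G_1$ and associated algebra $S_1$. Its relative $(\varphi,\Gamma)$-module is $\mathfrak D(L)=(L\otimes S_1)^{G_1}$. For generic fibres of small formal schemes this is the module of [An] and [AI].

For any quasi-compact $U$ and $pL=0$, put
$$T^i(U)=H^i(U,L\otimes\mathbb E/\mathbb E^{\circ\circ}),\qquad \widetilde T^i(U)=H^i(U_{K_\infty},L\otimes\mathcal T).$$

**3.5. Theorem.** *Let $U$ be small.*

1. *There is a natural isomorphism $R\Gamma(U,L\otimes\mathbb E)\cong R\Gamma(\mathbf Z_p^d,\mathfrak D(L))$, compatible with the maps to $R\Gamma(U,L\otimes\widetilde{\mathbb E})$.*
2. *For $L=\mathbf F_p$, the map $\widetilde E^+\otimes_{E^+}T^i(U)\to\widetilde T^i(U)$ is an isogeny for each $i$.*

*Proof.* Let $B$ be a Banach space over $E$ with a continuous semilinear automorphism $\gamma$. Let $\ell(B)$ be the space of sequences $(b_n)_{n\ge0}$ with $\sup|\pi|^{-cn}\|b_n\|<\infty$. Define a complex in degrees $0$ and $1$ by
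$$\operatorname{An}(B)=\big[\ell(B)\xrightarrow{\partial}\ell(B)\big],\qquad(\partial b)_n=b_{n+1}-\Delta b_n.$$
In terms of $F(z)=\sum b_n\binom zn$ we have $\partial F(z)=F(z+1)-\gamma F(z)$. Let $a\in E$ act on the two terms as multiplication by the functions $\gamma^z(a)$ and $\gamma^{z+1}(a)$ respectively. By (3.2.1) this makes $\operatorname{An}(B)$ a complex of Banach spaces over $E$, with an $E$-linear map $\operatorname{An}(B)\to B$, $b\mapsto b_0$. If $B$ is a complex, we take the total complex.

The same formulas give an $E^+$-linear sequence of sheaves
$$0\to\mathbb E^{\circ\circ}\xrightarrow{(\Delta^n)}\prod_n\pi^{cn}\widetilde{\mathbb E}^{\circ\circ}\xrightarrow{\partial}\prod_n\pi^{cn}\widetilde{\mathbb E}^{\circ\circ}\to0.\tag{3.5.1}$$
It is exact on sections over every $Y$ as in 3.1. Indeed, shifting Mahler coefficients gives an isometric right inverse $\sigma$ of $\Delta$, and $b_n=-\sum_{j\ge0}\sigma^{j+1}b'_{n+j}$ solves $\partial b=b'$.

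Write $\mathcal C(-)$ for continuous cochains of $\mathbf Z_p^d$. By 2.4(1), $R\Gamma(U,\widetilde{\mathbb E}^{\circ\circ})=\mathcal C(\widetilde S^{\circ\circ})$. So by (3.5.1), the map $R\Gamma(U,\mathbb E)\to R\Gamma(U,\widetilde{\mathbb E})$ is represented by $\operatorname{An}\mathcal C(\widetilde S)\to\mathcal C(\widetilde S)$. The subsheaves marked $\circ\circ$ correspond to open bounded subcomplexes.

Lemma 7.1 gives a $\mathcal G$-stable decomposition $\widetilde S=S\oplus S'\oplus S''$ with $S\oplus S'=\widetilde E\widehat\otimes_ES$. By Proposition 7.2, the maps
$$\operatorname{An}\mathcal C(\widetilde S)\longleftarrow\operatorname{An}\mathcal C(S)\longrightarrow\mathcal C(S),\qquad \widetilde E\widehat\otimes_E\mathcal C(S)\longrightarrow\mathcal C(\widetilde S)$$
are quasi-isomorphisms. This proves (1) for $L=\mathbf F_p$. In general, apply it to $U_1$, tensor with $L$, and take $G_1$-cohomology, using that $S_1/S$ is Galois.

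By the open mapping theorem, $\widetilde E\widehat\otimes_E-$ preserves quasi-isomorphisms of Banach complexes. So the cone of $\widetilde E\widehat\otimes_E\operatorname{An}\mathcal C(\widetilde S)\to\mathcal C(\widetilde S)$ is acyclic. By the same theorem, each cohomology group of its quotient by an open bounded subcomplex is killed by a power of $\pi$. This is (2). ∎

# II. Global Theory

## 4. The cohomology of the imperfect period sheaf

**4.1. Theorem.** *Let $X$ be a rigid space over $K$ and $L$ a local system of finite $\mathbf Z/p^s$-modules.*

1. *The fibre of $\varphi-1$ on $R\Gamma(X,L\otimes\mathbb A)$ is $R\Gamma(X_{K_\infty},L)$. If $\Gamma_K$ is procyclic, the Herr complex $L\otimes\mathbb A\to(L\otimes\mathbb A)^2\to L\otimes\mathbb A$ is a resolution of $L$.*
2. *If $K=K_0$, $pL=0$ and $X$ is quasi-compact, then $\widetilde E^+\otimes_{E^+}T^i(X)\to\widetilde T^i(X)$ is an isogeny for each $i$.*
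3. *The linearization of $\varphi$ on the $\mathbf A_K$-module $H^i(X,L\otimes\mathbb A)$ is bijective.*
4. *If $X=\operatorname{Spa}K$ and $L$ corresponds to $V$, then $R\Gamma(X,L\otimes\mathbb A)=D(V)$, placed in degree $0$.*

*Proof.* Part (1) follows from 3.2(2) and the acyclicity of the $\Gamma_K$-module of locally constant functions on $\Gamma_K$. For the rest we may take $K=K_0$.

(2) Every quasi-compact rigid space receives a surjection from a finite disjoint union of small affinoids on which $L$ is trivial. To see this, cover it by affinoids, resolve their reduced spectra [Te], and localize. Such a surjection is a v-cover [Sc4, Lemma 12.11]. Thus $X$ has a hypercover by finite disjoint unions of such affinoids. Apply its spectral sequence to the cone of
$$\widetilde E^+\otimes_{E^+}L\otimes\mathbb E/\mathbb E^{\circ\circ}\to L\otimes\widetilde{\mathbb E}/\widetilde{\mathbb E}^{\circ\circ}.$$
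Finitely many terms contribute to each degree, and each is killed by a power of $\pi$ by 3.5(2).

(3) Since $\varphi$ is finite free on $\mathbf A_K$, dévissage and passage to the limit reduce us to the situation of (2). On $Y$ as in 3.1, the sheaf $\mathbb E^{\circ\circ}$ is acyclic by (3.5.1), and its sections are $\pi$-adically complete. So $R\Gamma(X,L\otimes\mathbb E^{\circ\circ})$ is derived $\pi$-complete. By (2) and faithful flatness, $\varphi^*T^i\to T^i$ is an isogeny. The cone of the linearized Frobenius on $R\Gamma(X,L\otimes\mathbb E)$ is therefore derived $\pi$-complete. As $\pi$ is invertible on it, it vanishes.

(4) For $pV=0$ this is 3.5(1) with $d=0$. In general, dévissage shows that the higher cohomology vanishes, and that $H^0$ is an étale $\varphi$-module over $\mathbf A_K$ whose base change to $W(\widetilde E)$ is $\widetilde D(V)$. This base change is fully faithful on étale $\varphi$-modules [Fo2], so $H^0=D(V)$. ∎

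The completeness used in (3) also gives, in the situation of (2), exact sequences
$$0\to\operatorname{Ext}^1_{E^+}(E,T^{i-1}(X))\to H^i(X,L\otimes\mathbb E)\to\operatorname{Hom}_{E^+}(E,T^i(X))\to0.\tag{4.1.1}$$
The same holds for $\widetilde{\mathbb E}$ and $\widetilde T$.

**4.2. The comparison maps.** Let $f:U\to\operatorname{Spa}K$ be quasi-compact. The cohomology sheaves of $Rf_{\text{ét}*}L$ are the discrete $G_K$-modules $V^i(U)=H^i(U_C,L)$. Adjunction gives $R\Gamma(K,Rf_{\text{ét}*}L\otimes\mathbb A_s)\to R\Gamma(U,L\otimes\mathbb A_s)$. By 4.1(4), and by Galois descent in the perfect case, we obtain
$$D(V^i(U))\to H^i(U,L\otimes\mathbb A_s),\qquad\widetilde D(V^i(U))\to H^i(U,L\otimes\widetilde{\mathbb A}_s).\tag{4.2.1}$$
These maps are $(\varphi,\Gamma_K)$-equivariant, natural in $U$, and compatible with long exact sequences in $L$. After restriction to $U_C$ they are induced by the natural map $V^i(U)\otimes W_s(C^\flat)\to H^i(U_C,L\otimes W_s(\mathcal O^\flat))$.

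## 5. Wild inertia and primitive comparison

In this section $pL=0$. The following result contains Theorem B.

**5.1. Theorem.** *For a rigid space $X=\bigcup X_n$ over $K$, the following are equivalent.*

- (a) *$(X,L)$ satisfies primitive comparison.*
- (b) *For all $i$ and $n$ there is $m\ge n$ such that $P_K$ does not act faithfully on the image of $V^i(X_m)\to V^i(X_n)$.*
- (c) *For all $i$ and $n$ there is $m\ge n$ such that this image has bounded ramification.*
- (d) *For all $i$ and all complete algebraically closed $C'\supset C$, the map $V^i(X_n)\to H^i(X_{n,C'},L)$ is a pro-isomorphism.*

*These conditions hold if $P_K$ acts faithfully on none of the groups $H^i(X_C,L)$.*

We first analyse a quasi-compact space $U$. Put $T_C^i(U)=H^i(U_C,L\otimes\mathcal T)$ and consider the natural map
$$\alpha^i:V^i(U)\otimes J\to T^i_C(U).$$
Define
$$Q^i(U)=\operatorname{coker}\alpha^i,\qquad N^i(U)=\{v:\alpha^i(v\otimes1)=0\},\qquad\Pi^i(U)=V^i(U)/N^i(U).$$

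**5.2. Lemma.**

1. *$\ker\alpha^i=N^i\otimes J$.*
2. *There is a natural exact sequence $0\to Q^i\xrightarrow{\varphi-1}Q^i\to N^{i+1}\to0$.*
3. *For every $g\ne1$ in $P_K$, the operator $g-1$ is surjective on $N^i$.*

*Proof.* Part (1) follows from Lemma 8.1.

By (2.3.1), the cokernel of $\varphi-1$ on $T_C^i$ is $N^{i+1}$, and its kernel lies in the image of $\alpha^i$. On that image $\varphi-1$ is surjective, because it is so on $J$. The snake lemma gives (2).

The element $g$ topologically generates a copy of $\mathbf Z_p$. So $T_C^{i-1}/(g-1)=H^1(\mathbf Z_p,T_C^{i-1})$, which vanishes by 2.4(2) and (3). As $N^i$ is a quotient of $T_C^{i-1}$, we get (3). ∎

The next proposition is the main step.

**5.3. Proposition.** *Let $U\subset U'$ be quasi-compact. If $N^{i+1}(U')\to N^{i+1}(U)$ is zero, then so is $Q^i(U')\to Q^i(U)$.*

*Proof.* Regarding the spaces over $K_0$ replaces each map by a finite sum of its conjugates, so we may take $K=K_0$.

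Let $\widetilde Q(U)$ be the cokernel of the map $\widetilde D(V^i(U))\to\widetilde T^i(U)$ induced by (4.2.1). It is firm and torsion, with bijective $\varphi$. By 2.4, $Q^i(U)=\widetilde Q(U)\otimes\mathcal O_C^\flat$ and $Q^i(U)^{H_K}=\widetilde Q(U)$.

Let $M(U)\subset\widetilde Q(U)$ be the image of $T^i(U)$. The module $\widetilde D(V^i)=\widetilde E^+\otimes D(V^i)$ maps to $\widetilde T^i$ through $\widetilde E^+\otimes T^i$, and $D(V^i)$ maps to zero in $M(U)$. Hence the kernel and cokernel of
$$\widetilde E^+\otimes_{E^+}M(U)\to\widetilde Q(U)$$
are quotients of those in 4.1(2). They are killed by some $\pi^h$. The same applies to $U'$.

Let $z\in M(U)$ come from $M(U')$. The class of $\varepsilon^{1/p}z$ in $Q^i(U)/(\varphi-1)=N^{i+1}(U)$ comes from $U'$, so it is zero. Thus $\varepsilon^{1/p}z=\varphi(y)-y$ with $y\in Q^i(U)$. By 5.2(2), $y$ is unique. It is therefore $H_K$-invariant, and lies in $\widetilde Q(U)$. Lemma 8.2 gives $\pi^{2h+2}z=0$.

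It follows that a power of $\pi$ kills the image of $\widetilde Q(U')\to\widetilde Q(U)$. Frobenius is bijective on this image, so it is almost zero. Being firm, it is zero. ∎

**5.4. Proposition.** *The module $\Pi^i(U)$ is countable and has bounded ramification.*

*Proof.* We may take $K=K_0$, because each $H_{K_0}^u$ contains some $H_K^{u'}$.

Every ideal of a rank one valuation ring is countably generated. So countably generated modules over such a ring are stable under subquotients and extensions. The terms of $\mathcal C(\widetilde S)$ are Banach spaces of countable type. The hypercover in the proof of 4.1(2) therefore shows that $\widetilde T^i$ is countably generated. Hence $T_C^i$ is countably generated over $\mathcal O_C^\flat$. It contains $\Pi^i\otimes J$ by 5.2(1), so $\Pi^i$ is countable.

Let $M\subset\widetilde T^i$ be the image of $T^i$, and let $\pi^h$ kill the kernel of $\widetilde E^+\otimes M\to\widetilde T^i$. For a finite submodule $W\subset\Pi^i$ put
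$$\widetilde\Lambda=\widetilde D(W)\cap(W\otimes\mathfrak m),\qquad\Lambda=D(W)\cap\widetilde\Lambda.$$
By 5.2(1), the maps (4.2.1) induce injections $D(W)/\Lambda\subset M$ and $\widetilde D(W)/\widetilde\Lambda\subset\widetilde T^i$. Tensoring the first with $\widetilde E^+$ gives $\pi^h\widetilde\Lambda\subset\widetilde E^+\Lambda$. Now apply $\varphi$, which is bijective on $\widetilde\Lambda$, and use faithful flatness. We obtain $\pi^{ph}\Lambda\subset E^+\varphi(\Lambda)$. By Lemma 8.3, $H_K^u$ acts trivially on $W$ for $u>2ph+1$. This bound does not depend on $W$. ∎

**5.5. Lemma.** *Fix $i$ and write $V_n=V^i(X_n)$, $N_n=N^i(X_n)$. Suppose that $P_K$ acts faithfully neither on $\varprojlim^1V_n$ nor on the image of $\varprojlim V_m$ in any $V_n$. Then $(N_n)$ is pro-zero.*

*Proof.* Fix $n$. For $m\ge n$ let $B_m\subset A_m\subset V_n$ be the images of $N_m\subset V_m$. Put $\widehat V=\varprojlim_mV_n/A_m$. The cokernel of $V_n\to\widehat V$ is $\varprojlim^1A_m$, a quotient of $\varprojlim^1V_m$. So it is killed by $g-1$ for some $g\ne1$ in $P_K$.

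The operator $g-1$ is locally nilpotent on the discrete module $V_n$, hence on $\widehat V$. By Baire's theorem, one of the closed subgroups $\ker(g-1)^j\subset\widehat V$ is open. So there is $m$ with $(g-1)^jA_m\subset A_{m'}$ for all $m'$. By 5.2(3), $B_m\subset A_{m'}$.

By 5.4, some $g'\ne1$ in $P_K$ acts trivially on $V_{m'}/N_{m'}$. Then
$$B_m=(g'-1)B_m\subset(g'-1)A_{m'}\subset B_{m'}.$$
Thus $(N_n)$ is Mittag-Leffler, and the stable image $B_m$ lies in the image of $\varprojlim V_{m'}$. Some nontrivial element of $P_K$ therefore acts trivially on $B_m$. By 5.2(3), $B_m=0$. ∎

**5.6. Proof of Theorem 5.1.** Consider the condition

(0) the tower $(N^i(X_n))_n$ is pro-zero for every $i$.

By 5.2(1) and 5.3, it is equivalent to all the $\alpha^i$ being pro-isomorphisms. This in turn means that the cones $Z_n$ of
$$R\Gamma(X_{n,C},L)\otimes J\to R\Gamma(X_{n,C},L\otimes\mathcal T)$$
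have pro-zero cohomology.

*(0) ⇔ (a).* Multiplication by $p^\flat$ is surjective on $\mathcal T$ and on $J$. Its kernels are firm, and almost isomorphic to $\mathcal O^+/p$ and $\mathcal O_C/p$. So (a) says that the fibres of $p^\flat$ on the $Z_n$ have pro-zero cohomology, and this follows from (0).

Conversely, (a) gives for each $n$ a transition map $H^i(Z_m)\to H^i(Z_n)$ that kills the $p^\flat$-torsion. By Frobenius, the same map kills the $(p^\flat)^{p^r}$-torsion for all $r$. So it is zero.

*(0) ⇒ (c) ⇒ (b) ⇒ (0).* The first implication is 5.4. The second holds because $H_K^u\neq1$. The third is 5.2(3).

*(0) ⇒ (d).* Tensor $Z_n$ with $\mathcal O_{C'}^\flat$, use 2.4(2), and take the fibre of $\varphi-1$.

*(d) ⇒ (0).* Let $k'$ be the perfection of $k(t)$. Put $K'=K\otimes_{W(k)}W(k')$, and let $C'$ be its completed algebraic closure. The map $P_{K'}\to P_K$ is surjective, since totally ramified extensions remain so after this base change.

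It is not injective. Indeed, for a uniformizer $\varpi$ of $E_K$, Artin–Schreier theory gives $H^1(P_K,\mathbf F_p)=\bigoplus_r\overline k\,\varpi^{-r}$, where $r$ runs over the positive rationals with $v_p(r)=0$. The same formula holds for $K'$ with $\overline{k'}$, so the class $t/\varpi$ does not come from $P_K$.

By (d), the kernel of $P_{K'}\to P_K$ acts trivially on the image of $H^i(X_{m,C'},L)\to H^i(X_{n,C'},L)$ for $m\gg n$. So $X_{K'}$ satisfies (b), hence (0). The tower $N^i(X_n)$ maps to its analogue over $C'$ with pro-zero kernel, again by (d). It is therefore pro-zero.

The last assertion of the theorem follows from 5.5 and the exact sequences
$$0\to{\varprojlim}^1V^{i-1}(X_n)\to H^i(X_C,L)\to\varprojlim V^i(X_n)\to0.\qquad∎$$

## 6. The (φ,Γ)-modules of a rigid space

For $pL=0$, call $H^i(X_C,L)$ *compact* if its image in each $V^i(X_n)$ is finite and its map to $\varprojlim V^i(X_n)$ has finite kernel. Finite groups are compact.

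**6.1. Theorem.** *Let $X$ be a rigid space over $K$ and $L$ a local system of finitely generated $\mathbf Z_p$-modules. Suppose that $H^i(X_C,p^aL/p^{a+1}L)$ is compact for all $i$ and $a$. Then the $H^i(X_C,L)$ are profinite, and there are natural $(\varphi,\Gamma_K)$-equivariant isomorphisms*
$$H^i(X,L\otimes\mathbb A)\cong D\big(H^i(X_C,L)\big),\qquad H^i\big(X_{K_\infty},L\otimes W(\mathcal O^\flat)\big)\cong\widetilde D\big(H^i(X_C,L)\big).$$

For proper $X$ the hypothesis holds by [Sc3, Thm. 3.17]. We begin with two statements modulo $p$.

**6.2. Lemma.** *Suppose that $pL=0$ and all $H^i(X_C,L)$ are compact. Then $(X,L)$ satisfies primitive comparison, and $V^i(X_m)\to V^i(X_n)$ has finite image for $m\gg n$.*

*Proof.* An infinite group cannot act faithfully on a finite one. So 5.5 gives condition (0), hence primitive comparison. The tower $V^i(X_n)$ is then pro-isomorphic to $\Pi^i(X_n)$. By 5.4 this is a tower of countable groups, and its $\varprojlim^1$ is finite.

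Such a tower is Mittag-Leffler [Gr]. Indeed, if the images in some term did not stabilize, the completion of that term with respect to them would be uncountable, and so would $\varprojlim^1$. The stable images are the images of the inverse limit, which are finite. ∎

**6.3. Proposition.** *Under the hypotheses of 6.2, the maps (4.2.1) for the $X_n$ are pro-isomorphisms.*

*Proof.* The conclusions of 6.2 persist when $X$ is regarded over $K_0$, so take $K=K_0$. Fix $i$. After passing to a subsequence, the image $W_n$ of $V^i(X_{n+1})$ in $V^i(X_n)$ is finite. By 5.6, $W_n\otimes J\to T_C^i(X_n)$ is a pro-isomorphism.

Consider $\beta_n:D(W_n)\to T^i(X_n)$. After the faithfully flat base change to $\mathcal O_C^\flat$, followed by the isogeny of 4.1(2), it becomes $W_n\otimes C^\flat\to T_C^i(X_n)$. Therefore, for $m\gg n$:

- the image of $\operatorname{coker}\beta_m$ in $\operatorname{coker}\beta_n$ is killed by a power of $\pi$;
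- the image of $\ker\beta_m$ in $\ker\beta_n$ lies in $W_n\otimes\mathfrak m$, so it is a lattice in a subspace of $D(W_n)$.

Both images are derived $\pi$-complete, so $R\operatorname{Hom}_{E^+}(E,-)$ kills them. Hence $\operatorname{Ext}^1(E,T^i(X_n))$ is pro-zero, and $D(W_n)\to\operatorname{Hom}(E,T^i(X_n))$ is a pro-isomorphism. This holds for every $i$, and (4.1.1) gives the claim for $\mathbb E$. The proof for $\widetilde{\mathbb E}$ is the same, with $\widetilde D$ and $\widetilde T$. ∎

**6.4. Proof of Theorem 6.1.** By 6.2, 6.3 and dévissage, for each $s$ the maps
$$D\big(H^i(X_{n,C},L/p^s)\big)\to H^i(X_n,L/p^s\otimes\mathbb A_s)$$
form a pro-isomorphism, and the tower $H^i(X_{n,C},L/p^s)$ is pro-isomorphic to a tower of finite $G_K$-modules. The same then holds along the diagonal $s=n$. Since $D$ takes finite modules to modules of finite length, all these towers are Mittag-Leffler. Passing to the limit gives the first isomorphism. The second follows in the same way. ∎

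**6.5. Proof of Theorem A.** As $L$ is free, its nonzero graded pieces are isomorphic to $L/p$. Finite generation in all degrees passes from $L$ to $L/p$, on either side of $(*)$. Over $\mathbf Z_p$ this follows from $0\to L\to L\to L/p\to0$. Over $\mathbf Z/p^s$ it follows from the resolution
$$0\to L/p\to L\xrightarrow{p}L\xrightarrow{p^{s-1}}L\to\cdots.$$
So if all $H^i(X_C,L)$ are finitely generated, Theorem 6.1 applies and gives both isomorphisms.

Conversely, assume the left-hand sides of $(*)$ are finitely generated. It suffices to show that the groups $H^i(X_C,L/p)$ are finite. Choose a hypercover of $X_{K_\infty}$ by countable disjoint unions of affinoid perfectoids trivializing $L/p$. It represents $R\Gamma(X_{K_\infty},L/p\otimes\mathcal O^\flat)$ by a complex $M$ of Fréchet spaces over $K_\infty^\flat$, and $R\Gamma(X_C,L/p\otimes\mathcal O^\flat)$ by $M\widehat\otimes C^\flat$.

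The cohomology of $M$ is finite-dimensional, so its differentials are strict. The functor $\widehat\otimes\,C^\flat$ preserves strict exact sequences of Fréchet spaces: reduce to closed subspaces of $C^\flat$ of countable type, which have Schauder bases, and lift null sequences. So $H^i(X_C,L/p\otimes\mathcal O^\flat)=H^i(M)\otimes C^\flat$ is finite-dimensional, with bijective Frobenius. On such a space $\varphi-1$ is surjective with finite kernel. The Artin–Schreier sequence shows that $H^i(X_C,L/p)$ is finite. ∎

**6.6. Remark.** If $X$ is quasi-compact and $pL=0$, the isomorphisms in degree $i$ need only the finiteness of $H^i(X_C,L)$ and $H^{i+1}(X_C,L)$. Indeed, 5.2(3) gives $N^i=N^{i+1}=0$, and 5.3 gives $Q^{i-1}=Q^i=0$. So the proof of 6.3 applies to $T^i$. Moreover $T^{i-1}$ is isogenous to a divisible module, so the $\operatorname{Ext}^1$ term in (4.1.1) vanishes.

## 7. Appendix I: Tate–Sen estimates

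We keep the notation of 3.4 and use spectral norms. Let $\tau_1,\dots,\tau_d$ be the generators of $\mathbf Z_p^d$ with $\tau_jx_j^a=\varepsilon^ax_j^a$. Lift $\gamma$ to the element of $\mathcal G$ fixing the chosen roots of the $t_j$.

**7.1. Lemma.** *We have $\widetilde S=\widehat\bigoplus_{a\in\mathcal I^{d+1}}Sx^a$, with equivalent norms. There is a constant $\kappa\geq 1$ such that, on $S$ and for all $n$,*
$$\|\tau_j^{p^n}-1\|\le\kappa|\pi|^{p^n},\qquad\|\gamma^{p^n}-1\|\le\kappa|\pi|^{p^{n+2}}.$$

*Proof.* By étaleness, $x_0,\dots,x_d$ is a $p$-basis of $S$. So each $f\in S$ is uniquely $\sum f_b^px^b$ with $0\le b_j<p$. The open mapping theorem gives $\max\|f_b\|^p\le\kappa\|f\|$ for some $\kappa\ge1$. The corresponding decomposition of $S^{1/p^n}$ over $S^{1/p^{n-1}}$ distorts norms by at most $\kappa^{1/p^n}$. The product of these constants converges, which proves the first claim.

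For $g\in\mathcal G$ let $\delta(g)$ be the norm of $g-1$ on $S$, and put $\eta(g)=\max_j\|gx_j-x_j\|$. The identity
$$gf-f=\sum_b(gf_b-f_b)^p\,g(x^b)+\sum_bf_b^p\,(gx^b-x^b)$$
gives $\delta(g)\le\kappa\max(\delta(g)^p,\eta(g))$. Also $\delta(g)\to0$ as $g\to1$. This is because $g$ tends to $1$ in operator norm on $E$, and tends to $1$ on finitely many affinoid generators of $S$. Hence $\delta(g)\le\kappa\eta(g)$ for $g$ near $1$. This gives the estimates for large $n$, and for all $n$ after enlarging $\kappa$. ∎

Let $S'$ be the completed sum of the $S\varepsilon^a$ with $0\ne a\in\mathcal I$. Let $S''$ be the completed sum of the $(\widetilde E\widehat\otimes_ES)x_1^{a_1}\cdots x_d^{a_d}$ with $0\ne a\in\mathcal I^d$. Then $\widetilde S=S\oplus S'\oplus S''$, and the three summands are $\mathcal G$-stable.

**7.2. Proposition.** *The map $\operatorname{An}\mathcal C(S)\to\mathcal C(S)$ is a quasi-isomorphism. The complexes $\operatorname{An}\mathcal C(S')$, $\mathcal C(S'')$ and $\operatorname{An}\mathcal C(S'')$ are acyclic.*

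*Proof.* Let $\operatorname{Kos}(B)$ be the Koszul complex of the $\tau_j-1$. It has one copy of $B$ for each $\Sigma\subset\{1,\dots,d\}$. With $\chi=1+p^2$, let $\gamma$ act on that copy by
$$\gamma_\Sigma=\Big(\prod_{j\in\Sigma}\frac{\tau_j-1}{\tau_j^\chi-1}\Big)\gamma.$$
The factors are units of $\mathbf F_p[[\mathbf Z_p^d]]$. The standard and Koszul resolutions of $\mathbf F_p$ over this ring are homotopy equivalent. So there is a homotopy equivalence $\mathcal C(B)\to\operatorname{Kos}(B)$ that commutes with $\gamma$ up to homotopy. All the maps and homotopies involved have norm at most $1$, so they extend to $\ell(-)$. We may therefore replace $\mathcal C$ by $\operatorname{Kos}$.

*The summand $S$.* Fix $\Sigma$ and write $\Delta=\gamma_\Sigma-1$. We have $\gamma_\Sigma^{p^n}=u\gamma^{p^n}$, where $u\equiv1$ modulo the elements $(\tau_j-1)^{p^{n+2}-1}$. By 7.1,
$$\big\|(\tau_j-1)^{p^{n+2}-1}\big\|\le\prod_{m=0}^{n+1}\|\tau_j^{p^m}-1\|^{p-1}\le\kappa^{(n+2)(p-1)}|\pi|^{p^{n+2}-1}.$$
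As $c<p^2$, it follows that $\|\Delta^{p^n}\|\le|\pi|^{cp^n}$ for large $n$. So $\sup_m|\pi|^{-cm}\|\Delta^mf\|$ is an equivalent norm on $S$. It is an $E$-norm by (3.2.1). For this norm, $\|\Delta\|\le|\pi|^c$.

Now $b\mapsto b_0$ identifies $\ker\partial$ with $S$. Given $b'\in\ell(S)$, the recursion $b_0=0$, $b_{n+1}=\Delta b_n+b'_n$ solves $\partial b=b'$ in $\ell(S)$. So $\operatorname{An}(S)\to S$ is a quasi-isomorphism for each $\Sigma$.

*The summand $S'$.* Use the new norm on each $S\varepsilon^a$. If $a$ has denominator $p^m$, put $e=\max(m-2,0)$ and $g=\gamma_\Sigma^{p^e}$. Then $\nu=a(\chi^{p^e}-1)$ is an integer with $v_p(\nu)\le1$, and
$$\Delta^{p^e}(f\varepsilon^a)=\big((\varepsilon^\nu-1)gf+(g-1)f\big)\varepsilon^a.$$
Since $|\varepsilon^\nu-1|\ge|\pi|^p>|\pi|^c$, this operator is invertible on $S\varepsilon^a$, with inverse of norm at most $|\pi|^{-p}$. The operator $\Delta$ has norm at most $1$ and preserves the sum of the terms with a given denominator. Hence $\Delta$ is invertible on $S'$, and $\|\Delta^{-1}\|\le|\pi|^{-p}$.

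On $\ell(S')$ we have $\partial=-\Delta(1-\Delta^{-1}\circ\text{shift})$, and $\|\Delta^{-1}\circ\text{shift}\|\le|\pi|^{c-p}<1$. So $\partial$ is bijective.

*The summand $S''$.* Fix $n$ with $\kappa|\pi|^{p^n}<|\pi|^{p^{n-1}}$. On a term with $a_j\ne0$, the operator $(\tau_j-1)^{p^n}$ acts on the coefficient by
$$(\varepsilon^{p^na_j}-1)\tau_j^{p^n}+(\tau_j^{p^n}-1),$$
and $|\varepsilon^{p^na_j}-1|\ge|\pi|^{p^{n-1}}$. So $\tau_j-1$ is invertible there, with inverse bounded independently of $a$. This gives a bounded contracting homotopy of $\operatorname{Kos}(S'')$, which extends to $\ell(\operatorname{Kos}(S''))$. ∎

## 8. Appendix II: Frobenius modules

**8.1. Lemma.** *Let $V$ be an $\mathbf F_p$-vector space, and $N\subset V\otimes J$ a firm $\mathcal O_C^\flat$-submodule with $\varphi(N)=N$. Then $N=W\otimes J$, where $W=\{v:v\otimes1\in N\}$.*

*Proof.* Intersections of two firm submodules are firm, so we may assume that $V$ is finite. Let $N'\subset V\otimes C^\flat$ be the preimage of $N$. The largest subspace contained in $N'$ is $\varphi$-stable, so it equals $W_0\otimes C^\flat$ for some $W_0\subset V$. Dividing by $W_0$, we may assume that $N'$ contains no line.

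The gauge of $N'$ is then a norm. All norms on $V\otimes C^\flat$ are equivalent, so $N'$ is bounded. A bounded $\varphi$-stable set lies in $V\otimes\mathcal O_C^\flat$. Thus $\mathfrak mN=0$, and $N=0$ by firmness. ∎

**8.2. Lemma.** *Let $\widetilde M$ be a firm torsion $\widetilde E^+$-module with bijective semilinear $\varphi$. Let $M\subset\widetilde M$ be a $\varphi$-stable $E^+$-submodule such that $\pi^h$ kills the kernel and cokernel of $\widetilde E^+\otimes_{E^+}M\to\widetilde M$, for an integer $h\geq 0$. If $z\in M$ and $\varepsilon^{1/p}z\in(\varphi-1)\widetilde M$, then $\pi^{2h+2}z=0$.*

*Proof.* We first show that $\varphi$ is locally nilpotent on $\widetilde M/M$. By firmness, any $w\in\widetilde M$ is divisible by a positive fractional power of $\pi$. So $\varphi^m(w)\in\pi^h\widetilde M\subset\widetilde E^+M$ for large $m$. As $M$ is torsion, $\widetilde E^+M=\bigcup_j\varphi^{-j}(E^+)M$. A further power of $\varphi$ therefore takes $w$ into $M$.

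Write $\varepsilon^{1/p}z=\varphi(y)-y$ and put $w=\varphi(y)$. Then $\varphi(w)-w=\varepsilon\varphi(z)\in M$. So $w$ is $\varphi$-fixed modulo $M$, and hence $w\in M$. Thus $y$ is the image of
$$1\otimes w-\varepsilon^{1/p}\otimes z\ \in\ \widetilde E^+\otimes M=\bigoplus_{a\in\mathcal I}\varepsilon^a\otimes M.$$

Let $\lambda$ be the infimum of the $r\ge0$ in $\mathbf Z[1/p]$ with $\pi^ry=0$, and put $n=\lfloor\lambda\rfloor+1$. Then $\pi^{n+h}$ kills the displayed element, so it kills both $w$ and $z$. The corresponding infimum for $w=\varphi(y)$ is $p\lambda$. Hence $p\lambda\le\lambda+1+h$. This gives $\lambda\le h+1$ and $n+h\le2h+2$. ∎

The last lemma is a standard application of Fontaine's method [Fo1].

**8.3. Lemma.** *Take $K=K_0$, and let $W$ be a finite $\mathbf F_p$-representation of $H_K$. Suppose that $D(W)$ has a $\varphi$-stable $E^+$-lattice $\Lambda$ with $\pi^h\Lambda\subset E^+\varphi(\Lambda)$. Then $H_K^u$ acts trivially on $W$ for $u>2h+1$.*

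*Proof.* Let $F/E$ be the splitting field of $W$ and put $m=2h+1$. We use the following criterion ([Fo1, Prop. 1.5], see also [Yo]). Suppose that $F$ embeds into every finite extension $F'/E$ admitting an $E^+$-algebra map $\eta:\mathcal O_F\to\mathcal O_{F'}/\pi^m$. Then the upper ramification breaks of $F/E$ are at most $m$.

Let $\Phi$ be the matrix of $\varphi$ on $\Lambda$, so that $\Phi$ and $\pi^h\Phi^{-1}$ are integral. The dual of $W$ is the group of solutions of $\varphi(y)=y\Phi$ in row vectors over $E^{\rm sep}$, and their coordinates generate $F$. The solutions are integral. Since $y=\varphi(y)\Phi^{-1}$, every nonzero solution has a coordinate dividing $\pi^h$.

Given $\eta$, the images of distinct solutions are therefore distinct modulo $\pi^{h+1}$. Lift such an image to a vector $y'$ over $\mathcal O_{F'}$. The map
$$w\mapsto\big(\varphi(w)+\varphi(y')-y'\Phi\big)\Phi^{-1}$$
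is a contraction on the vectors divisible by $\pi^{h+1}$. Its fixed point $w$ gives an exact solution $y'+w$. So $F'$ contains $\#W$ distinct solutions, and $F$ embeds into $F'$. ∎
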